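# The weak coupling limit of a surface growth equation with scaling-critical noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the surface growth equation $\partial_th+\Delta^2h+\lambda\Delta|\nabla h|^2=\eta$ with scaling-critical noise. This covers the conserved KPZ equation in dimension two and the Villain–Lai–Das Sarma equation in dimension four. The noise is cut off at scale $\epsilon$, and $\lambda=\hat\lambda/\sqrt{\log(1/\epsilon)}$ with $\hat\lambda$ small and fixed. We prove that with high probability the solution does not explode, and that it converges to the solution of a linear equation whose bi-Laplacian is multiplied by $(1+c_d\hat\lambda^2)^{1/3}$. We also compute the width of the surface. Both formulas confirm the one-loop renormalization group prediction. The proof uses neither an invariant measure nor a linearizing transformation.

## 1. Introduction

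We consider the equation
$$\partial_t h+\Delta^2h+\lambda\Delta|\nabla h|^2=(-\Delta)^{\beta/4}\xi \tag{1.1}$$
with periodic boundary conditions in dimension $1\le d\le4$, where $\xi$ is space–time white noise. We take the critical value $\beta=4-d$, for which (1.1) is invariant under $h(t,x)\mapsto h(\ell^4t,\ell x)$.

Two of these equations are standard models of growth with surface diffusion. For $d=2$ the noise has the law of the divergence of a white noise, and (1.1) is the conserved KPZ equation of Sun, Guo and Grant [SGG] in its physical dimension. For $d=4$ the noise is white, and (1.1) is the equation of Villain [V] and Lai and Das Sarma [LD] at its upper critical dimension. The one-loop computations of these papers predict that at length $\ell$ the bi-Laplacian acquires a factor $(1+c\lambda^2\log\ell)^{1/3}$, while the noise and the coupling do not change. According to Janssen [J], the coupling is renormalized at two loops.

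Blömker and Romito [BR2] constructed local solutions for $d=2$ and $\beta<1$ by subtracting the first terms of a chaos expansion. They left the case of rougher noise open. The general local theories [H, GIP, D] address the subcritical range $\beta<4-d$. At $\beta=4-d$ there are three further obstacles.

- No finite expansion leaves a remainder of better regularity, and all orders contribute to the limit.
- No explicit invariant measure, linearizing transformation or maximum principle is available.
- Even without noise, it is not known in these dimensions whether smooth solutions can blow up [BR1]. Existence up to a time independent of the cut-off is therefore part of the problem.

In this paper we prove the one-loop prediction in the weak coupling regime, where $\lambda^2\log\ell$ is a small constant.

We eliminate the scales one at a time. At each step the non-linearity is replaced by an effective one, a random power series in the remaining part of the solution. This recursion is Kupiainen's [K]; see [D] for its continuous version. At criticality the series cannot be truncated, so we control it as a whole.

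The main observation is that one step of the recursion is a contraction when differences are measured in $L^2$ over space–time, although it is expanding in $L^\infty$. Hence the whole effective non-linearity is a Lipschitz function of the noise, uniformly in the scale, and Gaussian concentration bounds its fluctuations. The idea of estimating renormalized quantities by Gaussian functional inequalities comes from [LOTT], in the subcritical setting. The mean of the effective non-linearity has only two marginal coefficients, and we compute their flow.

Weak coupling limits are known for several other critical equations. The results on the two-dimensional KPZ equation [CD, CSZ, G] start from the Cole–Hopf transformation. Those on the anisotropic KPZ and Burgers equations [CET, CGT] rest on a Gaussian invariant measure. The papers [DG] and [GRZ] treat a multiplicative heat equation and the Allen–Cahn equation with critical random data. The recent works [GR, DS] analyse by diagrams the four-dimensional Anderson model, which is linear. We know of no earlier rigorous result on (1.1) at criticality.

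### 1.1. Notations

Let $\mathbb T^d=\mathbb R^d/(2\pi\mathbb Z)^d$, and let $\mathring H^\gamma$ be the Sobolev spaces of functions with zero mean. We write $X=(t,x)$, $Y=(s,y)$, $|X|=|t|^{1/4}+|x|$ and $D=d+4$. The dual variable is $(\omega,k)$. A Fourier multiplier is identified with its symbol and with its kernel.

Four parameters $L,\delta,\rho,\hat\lambda_0$ are chosen in this order, depending only on $d$. The first is large and the others are small. Constants $A$ depend only on $d$, and constants $C$ only on $d$ and $L$. The constants in $\lesssim$ and $O(\cdot)$ may depend on all fixed data, but not on $\epsilon$ or on scale indices. The symbol $o(1)$ refers to $\epsilon\to0$.

## 2. Main results

### 2.1. The macroscopic limit

Let $W$ be a cylindrical Wiener process on $L^2(\mathbb T^d)$. Let $\Phi$ be the multiplier equal to $|k|^{(4-d)/2}$ for $k\ne0$ and to $0$ for $k=0$. Fix a radial function $\theta$ with values in $[0,1]$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$, and put $\theta_\epsilon=\theta(\epsilon k)$. The spectral Galerkin cut-off is allowed. Consider
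$$dh_\epsilon+\big(\Delta^2h_\epsilon+\lambda\Delta|\nabla h_\epsilon|^2\big)dt=\theta_\epsilon\Phi\,dW,\qquad h_\epsilon(0)=\theta_\epsilon h_0,\qquad \lambda=\frac{\hat\lambda}{\sqrt{\log(1/\epsilon)}}. \tag{2.1}$$
This problem has a unique mild solution up to the time $\tau_\epsilon$ at which $\|\nabla h_\epsilon\|_\infty$ explodes. With $B_d$ the unit ball of $\mathbb R^d$, set
$$c_d=\frac{3|B_d|}{(2\pi)^d},\qquad \nu=(1+c_d\hat\lambda^2)^{1/3}.$$
In particular $c_2=3/(4\pi)$ and $c_4=3/(32\pi^2)$.

**Theorem 2.1.** *There is $\hat\lambda_0=\hat\lambda_0(d)>0$ with the following property. Let $0<\hat\lambda\le\hat\lambda_0$, $h_0\in\mathring H^{d/2}$ and $T>0$. Then $\mathbb P[\tau_\epsilon>T]\ge1-\epsilon$ for all small $\epsilon$. Moreover, for every $\gamma>0$, $h_\epsilon$ converges in probability in $C([0,T];\mathring H^{-\gamma})$ to the solution of*
$$dz+\nu\Delta^2z\,dt=\Phi\,dW,\qquad z(0)=h_0. \tag{2.2}$$

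The limit is driven by the same Wiener process and does not depend on $\theta$. The non-linearity does not disappear: it converges to $(\nu-1)\Delta^2z$.

### 2.2. The width of the surface

**Theorem 2.2.** *Under the same assumptions, for every $t>0$,*
$$\frac{\lambda^2}{(2\pi)^d}\int_{\mathbb T^d}h_\epsilon(t,x)^2\,dx\longrightarrow\frac d4\Big((1+c_d\hat\lambda^2)^{2/3}-1\Big)\qquad\text{in probability.}$$

For the equation without non-linearity the limit is $dc_d\hat\lambda^2/6$, which is strictly larger. So the non-linearity smooths the surface.

Both theorems follow from Proposition 6.2, which identifies the effective equation at every intermediate scale.

**Remark 2.3.** After rescaling, (2.1) is the equation with cut-off $1$ and small coupling $\lambda$ on a torus of size $\ell=\exp(\hat\lambda^2/\lambda^2)$. The theorems give the predicted laws $(1+c_d\lambda^2\log\ell)^{1/3}$ and $(1+c_d\lambda^2\log\ell)^{2/3}$, exactly in $\hat\lambda$.

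We do not treat large $\hat\lambda$, nor $\ell\to\infty$ at fixed $\lambda$. In those regimes the field $\lambda h$ is not small on every scale, and one meets the open regularity problem for the deterministic equation.

## 3. The stochastic convolution

### 3.1. A periodic problem

We first solve a problem that is periodic in time, and return to (2.1) in Section 6. Fix $T$, put $T_\epsilon=\epsilon^{-5}>2T$, and let
$$\mathcal T=(\mathbb R/T_\epsilon\mathbb Z)\times\mathbb T^d.$$
Let $\xi$ be the white noise on $\mathcal T$ that equals $\dot W$ on $[0,T_\epsilon)$. The function $\sigma(t)$ is either identically $1$ (the *stationary case*) or the periodic extension of $\mathbf 1_{[0,T]}$ (the *switched case*).

Let $G=(i\omega+|k|^4)^{-1}$, acting on modes with $k\neq0$. For a deterministic $f\in L^2(\mathcal T)$ set
$$K=-\nabla\Delta G,\qquad g=\lambda/\rho,\qquad \zeta=\nabla G\,\theta_\epsilon\Phi(\sigma\xi+f).$$
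Suppose that $u$ solves
$$u=K(\rho\sigma\,u\cdot u)+g\zeta. \tag{3.1}$$
Then $u=g\nabla h$, where $h$ has zero spatial mean and
$$\partial_th+\Delta^2h+\Delta V=\theta_\epsilon\Phi(\sigma\xi+f),\qquad V=\lambda\sigma|\nabla h|^2. \tag{3.2}$$
The function $f$ will produce the initial condition. Unless stated otherwise, $f=0$ until Section 6.

### 3.2. Decomposition into scales

Put $\Lambda_j=L^j$ and $|X|_j=\Lambda_j|X|$. Let $N$ be the largest integer with $\Lambda_N\le1/\epsilon$.

Fix $\chi(\omega,k)\in[0,1]$ of Gevrey class $3/2$, even in $\omega$ and radial in $k$. We require $\chi=1$ where $\max(|\omega|^{1/4},|k|)\le\frac12$, and $\chi=0$ where this maximum is at least $1$. Let $\chi_j=\chi(\Lambda_j^{-4}\omega,\Lambda_j^{-1}k)$.

For $0\le j\le N$ let $\Pi_j=\chi_j$, and let $P_j$ be the same multiplier with $2\Lambda_j$ in place of $\Lambda_j$. These multipliers fix polynomials. Their kernels, with all derivatives, decay faster than $e^{-a|X|_j^{1/2}}$ for every $a$. Set $\Pi_{N+1}=P_{N+1}=I$. Then
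$$P_j\Pi_j=\Pi_j,\qquad P_{j+1}P_j=P_j,$$
and $\Pi_0$ kills every mode of $\mathcal T$ with $k\ne0$.

For $1\le j\le N+1$ let
$$K_j=(\Pi_j-\Pi_{j-1})K,\qquad\zeta_j=(\Pi_j-\Pi_{j-1})\zeta.$$
The operator $K_j$ kills functions that are affine in $x$, and by scaling
$$\int|K_j(X)|\,e^{|X|_j^{1/2}}dX\le C\Lambda_j^{-1}. \tag{3.3}$$
For $j=N+1$ this follows by summing over the pieces $\chi_i-\chi_{i-1}$, $i>N$.

The maximal function at scale $j$ of $a\ge0$ is
$$a^*(X)=\sup_Ye^{-\frac14|X-Y|_j^{1/2}}a(Y).$$
It satisfies $a^{**}=a^*$. It varies by a bounded factor on *cells*, that is, on parabolic boxes of size $\Lambda_j^{-1}$.

The local size of a vector field $v$ is $|v|_j(X)=\Lambda_j^{-1}|v(X)|$. Let $\Omega'$ be an event of probability at least $\frac12$, and put $\mathbb P'=\mathbb P[\,\cdot\,|\Omega']$. For any random object $v$ with a local size, define
$$\|v\|_{j,2}=\Lambda_j^{D/2}\big\||v|_j^*\big\|_{L^2(\mathcal T)},\qquad [v]_{j,p}=\sup_X\big\||v|_j^*(X)\big\|_{L^p(\mathbb P')}.$$
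Note that $\sup_X|v|_j\le A\|v\|_{j,2}$. Finally, $\operatorname{Lip}_j(v)$ is the best constant in
$$\|v(\xi)-v(\xi')\|_{j,2}\le\operatorname{Lip}_j(v)\,\|\xi-\xi'\|_{L^2(\mathcal T)},\qquad\xi,\xi'\in\Omega'.$$

**Lemma 3.1.** *For $1\le j\le N+1$ and $p\ge4$ we have $[\zeta_j]_{j,p}\le C\sqrt p$. The linear map from the forcing $\sigma\xi+f$ to $\zeta_j$ has norm at most $C$ from $L^2(\mathcal T)$ to $\|\cdot\|_{j,2}$.*

*Proof.* For $i\ge1$ consider the piece $\zeta^{(i)}=(\chi_i-\chi_{i-1})\zeta$. Put $\Lambda=\min(\Lambda_i,\Lambda_{N+1})$ and $R=\Lambda_i/\Lambda$. The multiplier that defines $\zeta^{(i)}$ is bounded by $C\Lambda^{-1-d/2}R^{-4}$ and supported in $|k|\le2\Lambda$, $|\omega|\le\Lambda_i^4$. Hence $\mathbb E|\zeta^{(i)}(X)|^2\le C\Lambda^2R^{-4}$.

This piece is reproduced by a kernel with time scale $\Lambda_i^{-4}$ and space scale $\Lambda^{-1}$. By Hölder's inequality, for $p\ge2$ its maximal function at scale $\Lambda$ satisfies
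$$(|\zeta^{(i)}|^*)^p\le C^pR^4\,q*|\zeta^{(i)}|^p$$
for a probability density $q$. So the first quantity in the lemma is at most $C\sqrt p\,R^{4/p-2}$ for this piece. By Plancherel's theorem the second is at most $CR^{-2}$. For $j\le N$ take $i=j$, and for $j=N+1$ sum over $i>N$. ∎

**Lemma 3.2.** *Let $Z$ be a real measurable function on $\Omega'$ such that $|Z(\xi)-Z(\xi')|\le\ell\|\xi-\xi'\|_{L^2}$ for all $\xi,\xi'\in\Omega'$. Then $\|Z-\mathbb E'Z\|_{L^p(\mathbb P')}\le A\sqrt p\,\ell$ for $p\geq1$.*

*Proof.* Let $m$ be a $\mathbb P'$-median of $Z$. The set $\Omega'\cap\{Z\le m\}$ has probability at least $\frac14$. By the Gaussian isoperimetric inequality [B, Section 4.3], its enlargement by the $L^2$-ball of radius $r$ has probability at least $1-Ae^{-r^2/4}$. Therefore $\mathbb P'[Z>m+\ell r]\le Ae^{-r^2/4}$. The lower tail is bounded in the same way. ∎

No convexity of $\Omega'$ is needed here.

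## 4. The effective non-linearity

### 4.1. Functionals

A *functional* is a series
$$F[\varphi](X)=\sum_{n\ge0}\int F^n(X;dY_1\cdots dY_n)\,\varphi(Y_1)\cdots\varphi(Y_n)$$
acting on vector fields $\varphi$ on $\mathbb R^{1+d}$. The $F^n(X;\cdot)$ are symmetric tensor-valued measures, and $F$ commutes with translations by the periods of $\mathcal T$. We use the maximum norm on vectors and sum total variations over input components.

The local size of $F$ is
$$|F|_j(X)=\Lambda_j^{-2}\sum_{n\ge0}(r\Lambda_j)^n\int|F^n|(X;dY)\,e^{a\max_i|X-Y_i|_j^{1/2}},\qquad r=a=1. \tag{4.1}$$
We only consider functionals for which it is bounded. A superscript $\flat$ on any norm indicates the weaker choice $r=\frac12$, $a=\frac14$. We also put
$$\|F\|_j=\sup_X\big|F-F[0]\big|_j(X).$$

We call $F$ *symmetric* if it is invariant under spatial translations and under permutations and sign changes of the spatial coordinates. In that case $F[0]$ depends only on $t$, and $F^1$ kills fields that depend only on $t$.

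The *marginal coefficients* $m(F)=(\mu,\kappa)$ are
$$\mu=\frac1d\int F^1(X;dY)\cdot(y-x),\qquad\kappa=\frac1d\operatorname{tr}\int F^2(X;dY_1dY_2).$$
They satisfy $|m(F)|\le A|F-F[0]|_j^\flat$. If $F$ is symmetric, they depend only on $t$. Moreover $F^1$ then acts as $\mu\nabla\cdot\varphi$ on fields affine in $x$ and independent of time, and $F^2$ acts as $\kappa\,\varphi\cdot\varphi$ on constant fields.

### 4.2. Elimination of one scale

Let $\mathcal U_j$ be the convex set of pairs $(F,w)$, with $w$ a vector field on $\mathcal T$, such that
$$\|F\|_j\le\delta,\qquad\|K_jF[0]\|_\infty\le\delta\Lambda_j,\qquad\|w\|_\infty\le\delta\Lambda_j.$$
The local size of a pair is the sum of the local sizes of its entries. The next two lemmas are deterministic and are proved in Appendix A.

**Lemma 4.1.** *Let $\delta$ be small and $(F,w)\in\mathcal U_j$. There is a series $\psi=\psi[\varphi]$ solving*
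$$\psi=K_jF[\varphi+\psi]+w,$$
*with $\|\psi\|_\infty\le\Lambda_j/4$ whenever $\|\varphi\|_\infty\le\Lambda_j/2$. The functional*
$$\mathcal C_j(F,w)[\varphi]=F[\varphi+\psi]-F[\varphi]$$
*is analytic in $(F,w)$. It does not change when a function of $t$ is added to $F[0]$. For $0\le l\le3$,*
$$\big|D^l\mathcal C_j(F,w)(v_1,\dots,v_l)\big|_j^\flat\le C\delta^{2-l}\prod_{i=1}^l|v_i|_j^*. \tag{4.2}$$
*If $F$ is symmetric, then $m(\mathcal C_j(F,0))=0$.*

For $j\le N$ define $\mathcal S_jH[\varphi]=P_jH[P_j\varphi]$. Then $\mathcal S_j\mathcal S_k=\mathcal S_j$ for $j<k$. Let $q_j(X)=\Lambda_j^De^{-\frac14|X|_j^{1/2}}$.

**Lemma 4.2.** *Let $L$ be large.*

1. *We have $|\mathcal S_jH|_j^*\le AL^2\,q_j*|H|^\flat_{j+1}$. If $H$ has no terms of order $n\le2$, then $L^2$ can be replaced by $L^{-1}$.*
2. *If $H$ is symmetric and $j<k$, then $m(\mathcal S_jH)=P_jm(H)$ and*
$$\|\mathcal S_jH\|_j\le A\sup|m(H)|+AL^{j-k}\|H\|_k^\flat .$$

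The factor $L^2$ in part 1 expresses that the non-linearity is strongly divergent. The next lemma shows that averaging overcomes it. For $p\ge4$ put
$$\mathcal N_j(H)=[H]_{j,p}+B\sqrt p\,\operatorname{Lip}_j(H),$$
where $B=B(d,L)$ is chosen in the proof.

**Lemma 4.3.** *If $L$ is large, then $\|\mathcal S_jH\|_{j,2}\le\frac18\|H\|_{j+1,2}^\flat$. If $H$ is random and $\mathbb E'H=0$, then*
$$\mathcal N_j(\mathcal S_jH)\le\tfrac14\mathcal N_{j+1}^\flat(H).$$

*Proof.* By Lemma 4.2(1) and Young's inequality, the first bound holds with the constant
$$AL^2(\Lambda_j/\Lambda_{j+1})^{D/2}=AL^{-d/2}.$$
We fix $L$ so large that this is at most $\frac18$. The same bound then holds for Lipschitz constants.

By Lemma 4.2(1) and Minkowski's inequality, the terms of order $n\ge3$ contribute at most $AL^{-1}[H]^\flat_{j+1,p}\le\frac18[H]^\flat_{j+1,p}$ to $[\mathcal S_jH]_{j,p}$.

For $n\le2$, the kernel of $\mathcal S_jH$ has the density
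$$\int P_j(X-X')\int H^n(X';dY)\prod_{i=1}^nP_j(Y_i-Z_i)\,dX'.$$
For fixed $X,Z$ this is linear in $H$. It is bounded by
$$C\Lambda_j^{2-n+nD}e^{-2\max_i|X-Z_i|_j^{1/2}}\|H\|^\flat_{j+1,2}.$$
Apply Lemma 3.2 to each component of the density and integrate in $Z$. The local size of these terms then has $L^p(\mathbb P')$ norm at most $C\sqrt p\operatorname{Lip}^\flat_{j+1}(H)$.

The output of $\mathcal S_j$ is reproduced by the multiplier $\chi$ at scale $4\Lambda_j$. So the maximal function of the local size is bounded by $A$ times its convolution with $q_j$. Altogether,
$$[\mathcal S_jH]_{j,p}\le\tfrac18[H]^\flat_{j+1,p}+C_1\sqrt p\operatorname{Lip}^\flat_{j+1}(H).$$
Take $B=8C_1$. ∎

### 4.3. Absence of large fields

Define the effective non-linearities by
$$F_{N+1}[\varphi]=\rho\sigma\,\varphi\cdot\varphi,\qquad F_{j-1}=\mathcal S_{j-1}\big(F_j+\mathcal C_j(F_j,g\zeta_j)\big), \tag{4.3}$$
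as long as $(F_j,g\zeta_j)\in\mathcal U_j$.

Suppose that two forcings differ by $f\in L^2(\mathcal T)$, and that both trajectories $F,F'$ lie in $\mathcal U_k$ for all $k>j$. Put $x_k=\|F_k-F_k'\|_{k,2}$. We use (4.2) on the segment between the two points of $\mathcal U_k$, together with Lemmas 3.1 and 4.3. This gives $x_{k-1}\le\frac12x_k+Cg\|f\|_{L^2}$, and therefore
$$\|F_j-F_j'\|_{j,2}\le Cg\|f\|_{L^2}. \tag{4.4}$$

Let $\Omega_j$ be the event that $(F_k,g\zeta_k)\in\frac12\mathcal U_k$ for all $k>j$. Given $\Omega'$, write
$$\bar F_k=\mathbb E'F_k,\qquad\mathring F_k=F_k-\bar F_k,\qquad\bar{\mathcal C}_k=\mathbb E'\mathcal C_k(F_k,g\zeta_k).$$

**Proposition 4.4.** *If $\hat\lambda\le\hat\lambda_0$ and $\epsilon$ is small, then $\mathbb P[\Omega_0]\ge1-\epsilon$. With $\Omega'=\Omega_0$, for all $k$ and $p\ge4$,*
$$\mathcal N_k(\mathring F_k)\le C\sqrt p\,g,\qquad\|\bar F_k\|_k\le\delta/4,\qquad|m(\bar{\mathcal C}_k)|\le Cg^2. \tag{4.5}$$

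*Proof.* Suppose that $\mathbb P[\Omega_j]\ge\frac12$, which is true for $j=N+1$, and take $\Omega'=\Omega_j$. We prove the first two bounds in (4.5) for $k\ge j$, and the third for $k>j$.

The event $\Omega_j$ is invariant under the spatial symmetries. So $\bar F_k$ and $\bar{\mathcal C}_k$ are symmetric, and $\mathbb E'\zeta_k=0$. By convexity, $(\bar F_k,0)\in\mathcal U_k$ for $k>j$. Put $v_k=(\mathring F_k,g\zeta_k)$.

*Fluctuations.* Comparing with the deterministic functional $\mathcal C_k(\bar F_k,0)$, we get from (4.2)
$$\mathcal N_k^\flat\big(\mathcal C_k(F_k,g\zeta_k)-\bar{\mathcal C}_k\big)\le C\delta\big(\mathcal N_k(\mathring F_k)+g\mathcal N_k(\zeta_k)\big).$$
For small $\delta$, Lemmas 3.1 and 4.3 give
$$\mathcal N_{k-1}(\mathring F_{k-1})\le\tfrac12\mathcal N_k(\mathring F_k)+C\sqrt p\,g.$$
Since $\mathring F_{N+1}=0$, the first bound follows.

*The mean.* Since $v_k$ is centred, Taylor's formula and (4.2) give
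$$|\bar{\mathcal C}_k-\mathcal C_k(\bar F_k,0)|_k^\flat\le Cg^2. \tag{4.6}$$
As $m(\mathcal C_k(\bar F_k,0))=0$, the third bound follows. Next,
$$\bar F_k=\mathcal S_kF_{N+1}+\sum_{i>k}\mathcal S_k\bar{\mathcal C}_i. \tag{4.7}$$
Lemma 4.2(2) and (4.2) with $l=0$ give
$$\|\bar F_k\|_k\le C(\rho+g^2N+\delta^2).$$
Since $g^2N\le\hat\lambda^2/\rho^2$, this is at most $\delta/4$ if $\delta$, $\rho$ and $\hat\lambda_0$ are chosen small in this order.

*The next step.* We have $K_jF_j[0]=K_j\mathring F_j[0]$. Hence on $\Omega_j\setminus\Omega_{j-1}$ the function $|v_j|_j$ exceeds $\delta/C$ somewhere. There are at most $C\epsilon^{-5-D}$ cells. Take $p=\log(1/\epsilon)$, so that $\sqrt p\,g=\hat\lambda/\rho$. Markov's inequality gives
$$\mathbb P[\Omega_j\setminus\Omega_{j-1}]\le C\epsilon^{-5-D}\Big(\frac{C\hat\lambda}{\rho\delta}\Big)^{\log(1/\epsilon)}\le\epsilon^2,$$
provided $\hat\lambda_0$ and $\epsilon$ are small. The induction therefore continues down to $j=0$, and $\mathbb P[\Omega_0]\ge1-(N+1)\epsilon^2$. ∎

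From now on $\Omega'=\Omega_0$.

## 5. The flow of the coefficients

Set
$$\nu_j=\Big(1+c_d\lambda^2\log\frac1{\epsilon\Lambda_j}\Big)^{1/3},\qquad0\le j\le N.$$

### 5.1. The stationary case

Here the means are also invariant under time translations. So $m_j=m(\bar F_j)=(\mu_j,\kappa_j)$ is constant, and $m_{j-1}-m_j=m(\bar{\mathcal C}_j)$.

**Proposition 5.1.** *In the stationary case,*
$$\max_{0\le j\le N}\big(|1+\mu_j-\nu_j|+|\kappa_j-\rho|\big)\longrightarrow0.$$

*Proof.* Fix an integer $M$ and consider a window $j<k\le n=j+M\le N$. Constants depend on $M$ only where this is indicated.

Write $(\mu,\kappa)=m_n$. By (4.5) and (4.7), $|m_n|\le C(\rho+g^2N)$. Let
$$\mathcal A[\varphi]=\mu\nabla\cdot\varphi+\kappa\,\varphi\cdot\varphi .$$
Run the recursion (4.3) from $E_n=\mathcal S_n\mathcal A$, with noise $\alpha\zeta_k$ in place of $g\zeta_k$. Denote the Taylor expansion in $\alpha$ of the resulting trajectory by
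$$E_k+\alpha E_k'+\alpha^2E_k''+\cdots.$$
The $E_k$ are deterministic and symmetric. As in the proof of Proposition 4.4, $\|E_k\|_k\le\delta/4$, so the expansion is well defined.

The term $E_k'$ is linear in $\zeta$. By Lemma 4.3, $\mathcal N_k(E_k')\lesssim1$, under both $\mathbb P$ and $\mathbb P'$.

**Step 1: the means.** Let $e_k=\|\bar F_k-E_k\|_k$. For $k<n$,
$$\bar F_k-E_k=\mathcal S_k(\bar F_n-E_n)+\sum_{k<i\le n}\mathcal S_k\big(\bar{\mathcal C}_i-\mathcal C_i(E_i,0)\big).$$
The marginal coefficients of $\bar F_n-E_n$, of $\mathcal C_i(\bar F_i,0)$ and of $\mathcal C_i(E_i,0)$ vanish. So Lemma 4.2(2), (4.2) and (4.6) give
$$e_k\le CL^{k-n}+C\delta\sum_{k<i\le n}L^{k-i}e_i+CMg^2.$$
By induction, $e_k\lesssim2^{k-n}+Mg^2$.

**Step 2: the fluctuations.** Define $R_n=\mathring F_n$ and
$$R_{k-1}=\mathcal S_{k-1}\big(R_k+D\mathcal C_k(\bar F_k,0)(R_k,g\zeta_k)\big).$$
By (4.2) and (4.5), $\mathring F_k$ satisfies the same recursion up to an error $O(g^2)$ in $[\,\cdot\,]_{k-1,4}$. Hence $[\mathring F_k-R_k]_{k,4}=O_M(g^2)$.

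The difference $R_k-gE_k'$ is centred. It satisfies the same recursion with the noise term replaced by
$$g\big(D\mathcal C_k(\bar F_k,0)-D\mathcal C_k(E_k,0)\big)(E_k',\zeta_k).$$
Put $x_k=\mathcal N_k(R_k-gE_k')$ with $p=4$. Then $x_n\lesssim g$, and Lemma 4.3 gives $x_{k-1}\le\frac12x_k+O(ge_k)$. Therefore
$$[\mathring F_k-gE_k']_{k,4}\lesssim g\,(3/4)^{n-k}+O_M(g^2).$$

We now expand $\bar{\mathcal C}_k$ to second order, using (4.2) with $l=3$. With $v_k'=(E_k',\zeta_k)$,
$$m(\bar{\mathcal C}_k)=\tfrac12g^2\,m\big(\mathbb E\,D^2\mathcal C_k(E_k,0)(v_k',v_k')\big)+O\big(g^2(3/4)^{n-k}\big)+O_M(g^3).$$
Here we have replaced $\mathbb E'$ by $\mathbb E$, at the cost of $O(g^2\sqrt\epsilon)$.

Differentiating the last assertion of Lemma 4.1 gives $m(D\mathcal C_k(E_k,0)(H,0))=0$ for symmetric $H$. So the first term on the right is $g^2m(\mathbb EE_{k-1}''-\mathbb EE_k'')$. Summing over the window,
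$$m_j-m_n=g^2m(\mathbb EE_j'')+O(g^2)+O_M(g^3). \tag{5.1}$$

**Step 3: the one-loop integrals.** Undo the $M$ steps of the auxiliary recursion. Its value at step $j$ is $P_j\mathcal A[w]$, where
$$w=P_j\varphi+(\Pi_n-\Pi_j)\big(K\mathcal A[w]+\alpha\zeta\big).$$
Let $\vartheta=\chi_n-\chi_j$, and note that $\theta_\epsilon=1$ on its support. Moving the linear part of $\mathcal A$ to the left, we get $w=P_j\varphi+\nabla b$ with
$$b=\Gamma\big(\alpha\Phi\xi-\Delta(\mu\nabla\cdot P_j\varphi+\kappa\,w\cdot w)\big),\qquad\Gamma=\frac{\vartheta}{i\omega+(1+\mu\vartheta)|k|^4}.$$
These identities hold for each Taylor coefficient in $(\alpha,\varphi)$. They extend to affine $\varphi(x)$ because all kernels decay rapidly.

The symbol $\Gamma$ is smooth and vanishes near the origin, so it kills polynomials. For affine $\varphi$ we thus have $b=\alpha b'+\alpha^2b''+\cdots$, where
$$b'=\Gamma\big(\Phi\xi-2\kappa\Delta(\varphi\cdot\nabla b')\big).$$
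By stationarity, each Taylor coefficient of $\mathbb E|\nabla b'|^2$ is a polynomial in $x$. It follows order by order that $\mathbb Eb''=0$. Hence
$$\mathbb EE_j''[\varphi]=\kappa\,\mathbb E|\nabla b'|^2.$$

Write $m(\mathbb EE_j'')=(\mu'',\kappa'')$. Let $\sum'$ denote $|\mathcal T|^{-1}$ times the sum over the frequencies of $\mathcal T$.

For constant $\varphi$, the field $b'$ is obtained from $\xi$ by the multiplier $\Gamma\Phi/(1-2i\kappa|k|^2(\varphi\cdot k)\Gamma)$. Expanding to second order in $\varphi$,
$$\kappa''=\frac{4\kappa^3}d{\sum}'|k|^{12-d}|\Gamma|^2\big(|\Gamma|^2-2\operatorname{Re}\Gamma^2\big).$$

For $\varphi(x)=x$, the terms of $b'$ of order zero and one in $\varphi$ are $b_0=\Gamma\Phi\xi$ and $b_1=-2\kappa\Gamma\Delta(x\cdot\nabla b_0)$. At $x=0$, the vector $\nabla b_1$ is obtained from $b_0$ by the multiplier
$$(k\cdot\nabla_k)\big(2i\kappa k|k|^2\Gamma\big)=2i\kappa k|k|^2(3\Gamma+k\cdot\nabla_k\Gamma).$$
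Therefore
$$\mu''=\frac{2\kappa}d\,\mathbb E[\nabla b_0\cdot\nabla b_1](0)=\frac{4\kappa^2}d{\sum}'|k|^{8-d}|\Gamma|^2\operatorname{Re}(3\Gamma+k\cdot\nabla_k\Gamma).$$

Both summands obey, together with their first derivatives, the bounds of a parabolically homogeneous function of degree $-D$. They vanish outside the frequency range from $\Lambda_j/2$ to $\Lambda_n$. In the range from $\Lambda_j$ to $\Lambda_n/2$ we have $\Gamma=(i\omega+a)^{-1}$ with $a=(1+\mu)|k|^4$.

Up to an error $O(1)$, we may therefore use this expression for $\Gamma$ and replace $\sum'$ by $(2\pi)^{-d-1}\int d\omega\,dk$ over the range from $\Lambda_j$ to $\Lambda_n$. By homogeneity, that region can be replaced by $\{\Lambda_j\le|k|\le\Lambda_n,\ \omega\in\mathbb R\}$. Now $k\cdot\nabla_k\Gamma=-4a\Gamma^2$, and
$$\int\Gamma|\Gamma|^2\frac{d\omega}{2\pi}=\frac1{4a^2},\qquad\int\Gamma^2|\Gamma|^2\frac{d\omega}{2\pi}=\frac1{8a^3},\qquad\int|\Gamma|^4\frac{d\omega}{2\pi}=\frac1{4a^3}.$$
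The $\omega$-integral in $\kappa''$ vanishes. The one in $\mu''$ equals $\kappa^2|k|^{-d}/(d(1+\mu)^2)$. Thus
$$\kappa''=O(1),\qquad\mu''=\frac{c_d\kappa^2}{3(1+\mu)^2}M\log L+O(1). \tag{5.2}$$

**Step 4: summation.** By (5.1) and (5.2),
$$\kappa_j-\kappa_n=O(g^2)+O_M(g^3),$$
$$(1+\mu_j)^3-(1+\mu_n)^3=c_dg^2\kappa_n^2M\log L+O(g^2)+O_M(g^3).$$
There are at most $N/M$ consecutive windows, and $g^2N\lesssim1$. An incomplete window contributes $O(Mg^2)$, and $m_N=(0,\rho)+O(g^2)$. Summing gives first $\kappa_j=\rho+O(1/M)+o(1)$. Since $g\rho=\lambda$, it then gives $(1+\mu_j)^3=\nu_j^3+O(1/M)+o(1)$. Both estimates are uniform in $j$, and $M$ is arbitrary. ∎

### 5.2. The switched case

**Proposition 5.2.** *In the switched case write $m(\bar F_n)=(\mu_n(t),\kappa_n(t))$. For fixed $\tau>0$, uniformly in $0\le n\le N$ and $t\in[\tau,T-\tau]$,*
$$|1+\mu_n(t)-\nu_n|\lesssim\tau^{-1}\Lambda_n^{-4}+o(1).$$

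*Proof.* Construct both cases from the same $\xi$, and mark the stationary one by a tilde. Let $J=\lceil\sqrt N\rceil$, and let $\dagger$ denote the maximal function at scale $J-1$. On $\Omega_0\cap\tilde\Omega_0$, iterating (4.2) and Lemma 4.2(1) gives, for $n\ge J$,
$$|F_n-\tilde F_n|_n\le C^N\Big(1-\sigma+g\sum_{k>J}|\zeta_k-\tilde\zeta_k|_k\Big)^\dagger. \tag{5.3}$$
The bracket is $O(N)$ everywhere.

On the slab $t\in[\tau/4,T-\tau/4]$ we have $\sigma=1$. There $\zeta_k-\tilde\zeta_k$ involves the kernel of $\nabla G(\Pi_k-\Pi_{k-1})$ only at time lags of at least $\tau/4$. At such lags this kernel and its derivatives are $O(e^{-c\Lambda_k^{1/2}})$, with integrable decay, for some $c=c(\tau)>0$. By Sobolev embedding, the supremum of the bracket over the slab has mean at most $\epsilon^{-C}e^{-c\Lambda_J^{1/2}}$.

For $t\in[\tau/2,T-\tau/2]$, points outside the slab enter (5.3) with weight at most $e^{-c\Lambda_J^{1/2}}$. Since $\Lambda_J^{1/2}/N\to\infty$, the right side of (5.3) tends to zero in mean, uniformly for these $t$.

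The marginal coefficients are bounded on the good events, so changing the conditioning costs $O(\epsilon)$. Proposition 5.1 now proves the claim for $n\ge J$, on the larger interval $[\tau/2,T-\tau/2]$.

For $n<J$, (4.5) and (4.7) give $\mu_n=P_n\mu_J+O(g^2J)$. Also $g^2J\to0$ and $\nu_n-\nu_J=o(1)$. The mass of $|P_n|$ at time lags above $\tau/2$ is $O(\tau^{-1}\Lambda_n^{-4})$, which completes the proof. ∎

## 6. Proof of Theorems 2.1 and 2.2

We work in the switched case, on $\Omega_0$. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P')$, with $p$ fixed.

### 6.1. Construction of the solution

Let $f=0$ on $[0,T]$, and
$$f(t)=2\Phi^{-1}\Delta^2e^{t\Delta^2}h_0\qquad\text{for }T-T_\epsilon<t<0.$$
Then $\|f\|_{L^2}\le A\|h_0\|_{H^{d/2}}$.

From now on $F_j$ and $\zeta_j$ are computed with this $f$. The mean $\bar F_j$ keeps its previous meaning, and $\mathring F_j=F_j-\bar F_j$. On $\Omega_0$ the unperturbed trajectory lies in $\frac12\mathcal U_j$. Since $g\to0$, (4.4) and Lemma 3.1 show inductively that the perturbed one lies in $\mathcal U_j$.

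By (4.4), (4.5) and Lemma 3.2, for every deterministic $Q\in L^2(\mathcal T)$,
$$[\mathring F_j]_{j,p}\lesssim g,\qquad\|\langle Q,\mathring F_j[0]\rangle\|_p\lesssim g\Lambda_j^{-d/2}\|Q\|_{L^2}. \tag{6.1}$$

Let $\psi_j$ be the series of Lemma 4.1 for $(F_j,g\zeta_j)$. Put
$$u_0=0,\qquad u_j=u_{j-1}+\psi_j[u_{j-1}].$$
By induction $\|u_j\|_\infty\le\Lambda_j$ and $P_ju_j=u_j$. Thus $F_{j-1}[u_{j-1}]=P_{j-1}F_j[u_j]$. A second induction gives
$$u_j=\Pi_j(KF_j[u_j]+g\zeta),$$
which is trivially true for $j=0$. So $u=u_{N+1}$ solves (3.1). With $h$ and $V$ as in (3.2),
$$u_j=g\Pi_j\nabla h,\qquad F_j[u_j]=gP_jV.$$

On $(T-T_\epsilon,0)$ the equation for $h$ is linear and has no noise. By periodicity,
$$h(0)=e^{-(T_\epsilon-T)\Delta^2}h(T)+\big(1-e^{-2(T_\epsilon-T)\Delta^2}\big)\theta_\epsilon h_0.$$
Hence $\|h(0)-\theta_\epsilon h_0\|_{C^1}\lesssim e^{-T_\epsilon/3}$.

On $[0,T]$, $h$ and $h_\epsilon$ solve the same pathwise mild equation. Put $r=g\nabla(h_\epsilon-h)$. As long as $\|r\|_\infty\le1$,
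$$\|r(t)\|_\infty\le C\|r(0)\|_\infty+C\epsilon^{-1}\int_0^t(t-s)^{-3/4}\|r(s)\|_\infty\,ds.$$
This gives $\|r(t)\|_\infty\le Ce^{CT\epsilon^{-4}}\|r(0)\|_\infty$. Since $T_\epsilon=\epsilon^{-5}$, we conclude that $\tau_\epsilon>T$ on $\Omega_0$, and that $h_\epsilon-h$ is exponentially small in $C([0,T];C^1)$.

This proves the first assertion of Theorem 2.1. It remains to prove the limits for $h$.

### 6.2. Moment bounds

We have $|F_j[u_j]-F_j[0]|\le\delta\Lambda_j^2|u_j|_j^*$. The equation for $\psi_j$ and (3.3) therefore give
$$|u_j|_j^*\le L^{-1}|u_{j-1}|_{j-1}^*+C\delta|u_j|_j^*+C|\mathring F_j|_j^*+g|\zeta_j|_j^*.$$
Hence $[u_j]_{j,p}\lesssim g$. Expanding $F_j[u_j]$, we get at every point, in $L^p(\mathbb P')$,
$$P_jV=g^{-1}\bar F_j[0]+g^{-1}\mathring F_j[0]+\bar F_j^1(\Pi_j\nabla h)+O(g\Lambda_j^2). \tag{6.2}$$
The first term depends only on $t$. The second and third are $O(\Lambda_j^2)$.

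For $j\ge1$ let $\pi_j=\chi_j(0,k)-\chi_{j-1}(0,k)$. These spatial multipliers sum to the identity on functions with zero mean. For $\nu'\in[1,\nu]$ and $t_0\in\{0,-\infty\}$, consider the test function
$$Q(s,y)=-\mathbf 1_{\{t_0<s<t\}}\big(\Delta\pi_je^{-\nu'(t-s)\Delta^2}\big)(x-y),$$
periodized to $\mathcal T$. It has zero spatial mean. Before periodization in time it satisfies, for some $c>0$,
$$\|Q(s,\cdot)\|_{L^1}\lesssim\Lambda_j^2e^{-c\Lambda_j^4(t-s)},\qquad\|Q\|_{L^2}\lesssim\Lambda_j^{d/2}.$$
Its total variation in $s$, with values in $L^1$, is $O(\Lambda_j^2)$.

For $j\le i\le N$ the symbol $P_i(0,k)$ equals $1$ on the support of $\pi_j$. It follows that $\|(1-P_i)Q\|_{L^1}\lesssim\Lambda_j^2\Lambda_i^{-4}$. Now
$$(1-P_n)V=\sum_{i=n}^N(1-P_i)P_{i+1}V.$$
So (6.2) gives
$$\|\langle Q,(1-P_n)V\rangle\|_p\lesssim L^{-2(n-j)},\qquad j\le n\le N. \tag{6.3}$$

**Lemma 6.1.** *For all $j\ge1$ and all $t,t',x$,*
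$$\|\pi_jh(t,x)\|_p\lesssim\min(1,\Lambda_N^2\Lambda_j^{-2}),\qquad\|\pi_jh(t,x)-\pi_jh(t',x)\|_p\lesssim\Lambda_j^2|t-t'|^{1/2}.$$

*Proof.* The linear part $G\theta_\epsilon\Phi(\sigma\xi+f)$ satisfies these bounds by Plancherel's theorem. The rest of $\pi_jh(t,x)$ is $\langle Q,V\rangle$ with $\nu'=1$ and $t_0=-\infty$. The first bound follows from (6.2) and (6.3) with $n=j$. If $j>N$, use only (6.2) at step $N+1$.

For the increment, let $Q'$ be the difference of the two test functions. Then
$$\|Q'\|_{L^1}\lesssim\Lambda_j^2\min(|t-t'|,\Lambda_j^{-4}),\qquad\|(1-P_i)Q'\|_{L^1}\lesssim\Lambda_j^2\min(|t-t'|,\Lambda_i^{-4}).$$
It remains to note that $\sum_i\Lambda_i^2\min(|t-t'|,\Lambda_i^{-4})\lesssim|t-t'|^{1/2}$. ∎

### 6.3. The effective equation at each scale

Let $z_j$ solve
$$dz_j+\nu_j\Delta^2z_j\,dt=\theta_\epsilon\Phi\,dW,\qquad z_j(0)=\theta_\epsilon h_0.$$

**Proposition 6.2.** *For every $t\in(0,T)$,*
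$$\max_{1\le j\le N-\sqrt N}\ \sup_x\|\pi_j(h-z_j)(t,x)\|_2\longrightarrow0.$$

*Proof.* Take $Q$ with $\nu'=\nu_j$ and $t_0=0$. Up to an exponentially small error from the initial condition,
$$\pi_j(h-z_j)(t,x)=\langle Q,V-(\nu_j-1)\Delta h\rangle.$$
Fix a large $M$ and put $n=j+M$. By (6.1), (6.2) and (6.3), in $L^2(\mathbb P')$,
$$\langle Q,V\rangle=\langle Q,\bar F_n^1(\Pi_n\nabla h)\rangle+O\big(L^{-2M}+L^{-Md/2}+gL^{2M}\big).$$

The operator $\bar F_n^1\Pi_n$ commutes with spatial multipliers. So we may replace $\nabla h$ by
$$w=(\pi_{j-1}+\pi_j+\pi_{j+1})\nabla h,\qquad\text{where }\pi_0=0.$$
By Lemma 6.1 and Bernstein's inequality, in $L^2(\mathbb P')$,
$$w(s',y')=w(s',y)+(y'-y)\cdot\nabla w(s,y)+O\big(\Lambda_j^3|y'-y|^2+\Lambda_j^4|y'-y||s'-s|^{1/2}\big).$$
Apply $\bar F_n^1\Pi_n$ at the point $(s,y)$. The first term is killed by symmetry, and the second gives $\mu_n(s)\nabla\cdot w(s,y)$. The $l$-th absolute parabolic moment of the kernel is $O(\Lambda_n^{1-l})$. So the error term contributes $O(\Lambda_j^2L^{-M})$.

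Since $\langle Q,\Delta h\rangle=\langle Q,\nabla\cdot w\rangle$, we obtain
$$\|\pi_j(h-z_j)(t,x)\|_2\lesssim L^{-M/2}+o(1)+\int_0^t\Lambda_j^4e^{-c\Lambda_j^4(t-s)}|1+\mu_n(s)-\nu_j|\,ds.$$
Take $\tau=L^{-2M}$, with $M$ so large that $2\tau<t<T-\tau$. The part $s<\tau$ of the integral is $O(\tau/t)$. By Proposition 5.2 and $\nu_n-\nu_j=o(1)$, the rest is $O(L^{-2M})+o(1)$. Let first $\epsilon\to0$ and then $M\to\infty$. ∎

### 6.4. Conclusion

*Proof of Theorem 2.1.* For fixed $j$ we have $\nu_j\to\nu$. So Proposition 6.2 gives $\pi_j(h-z)(t)\to0$ in $L^2(\mathbb P';L^2(\mathbb T^d))$ for each $t\in(0,T)$.

The solution $z$ of (2.2) satisfies $\|\pi_jz(t,x)\|_p\lesssim1$ and the increment bound of Lemma 6.1. By Kolmogorov's criterion, the convergence is therefore uniform in time for each $j$. The same criterion, applied on intervals of length $\Lambda_j^{-4}$, gives for large $p$
$$\mathbb E'\sup_{t\le T}\|\pi_j(h-z)(t)\|_{L^2}\lesssim\Lambda_j^{4/p}.$$
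Choose $4/p<\gamma$, multiply by $\Lambda_j^{-\gamma}$ and sum over $j$. Dominated convergence gives $\mathbb E'\sup_{t\le T}\|h-z\|_{H^{-\gamma}}\to0$. Since $\mathbb P[\Omega_0]\to1$, the theorem follows. ∎

*Proof of Theorem 2.2.* Take $T>t$ and put $\tilde z=\sum_{j\le N}\pi_jz_j$. By almost orthogonality, Lemma 6.1 and Proposition 6.2,
$$\mathbb E'\|h(t)-\tilde z(t)\|_{L^2}^2=o(N).$$
As $\lambda^2N\lesssim1$, it suffices to prove the limit for $\tilde z$.

The mean of $\tilde z(t)$ is bounded in $L^2$. Its centred Fourier coefficients are Gaussian, independent up to conjugation, and have variance $O(|k|^{-d})$. Hence $\|\tilde z(t)\|_{L^2}^2$ has bounded variance.

For $|k|\le\Lambda_N/2$, the variance of the $k$-th coefficient is asymptotic, as $|k|\to\infty$ and $\epsilon\to0$, to
$$\frac1{2|k|^d}\Big(1+c_d\lambda^2\log\frac1{\epsilon|k|}\Big)^{-1/3}.$$
Since $|S^{d-1}|/(2\pi)^d=dc_d/3$, the limit is
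$$\frac{dc_d\hat\lambda^2}6\int_0^1(1+c_d\hat\lambda^2a)^{-1/3}\,da=\frac d4\Big((1+c_d\hat\lambda^2)^{2/3}-1\Big).\qquad∎$$

## Appendix A. Bounds on the non-linear step

*Proof of Lemma 4.1.* By scaling we may take $\Lambda_j=1$. Give vector-valued series the norm $|||\cdot|||$ defined as the supremum over $X$ of (4.1) with $r=\frac12$ and $a=1$, and use the same norm for scalar series. The identity series $\varphi$ has norm $\frac12$.

The function $|X|^{1/2}$ is subadditive. So in a composition the weight of the resulting kernel is at most the product of the weights of its factors. If $\Psi,\Psi'$ have norm at most $\frac34$, this gives
$$|||F[\Psi]-F[0]|||\le\delta,\qquad|||F[\Psi]-F[\Psi']|||\le2\delta\,|||\Psi-\Psi'|||.$$
By (3.3), for small $\delta$ the map $\psi\mapsto K_jF[\varphi+\psi]+w$ is a contraction of the ball of radius $\frac14$. Its fixed point satisfies $|||\psi|||\le C\delta$, and so $|||\mathcal C_j|||\le C\delta^2$.

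The argument also works for complex data in a larger multiple of $\mathcal U_j$, which gives analyticity. The term $F[0]$ enters only through $K_jF[0]$, which gives the stated invariance.

To prove (4.2), introduce scalar fields $\eta_1,\dots,\eta_l$ as additional variables of all series, with radius $1$ and with the same weight. Consider the pair
$$(F,w)(X)+\delta\sum_{i=1}^l\eta_i(X)\,\frac{v_i(X)}{|v_i|_j(X)},$$
where $0/0=0$. It satisfies the bounds defining $\mathcal U_j$ with $C\delta$ in place of $\delta$; the terms without a factor $\varphi$ play the role of $F[0]$. The preceding argument applies, and the resulting series in $(\varphi,\eta)$ has norm at most $C\delta^2$.

The part of this series that is linear in each $\eta_i$, evaluated at $\eta_i=|v_i|_j/\delta$, is $D^l\mathcal C_j(F,w)(v_1,\dots,v_l)$. Now
$$|v_i|_j(Y)\le|v_i|_j^*(X)\,e^{\frac14|X-Y|^{1/2}}.$$
Each $\eta_i$ thus uses a quarter of the weight. Since $l\le3$, at least a quarter remains for the variables $\varphi$. This is (4.2).

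Finally, let $F$ be symmetric and $w=0$. Then $K_jF[0]=0$, so $\psi[0]=0$. The linear term of $\psi$ is
$$\psi^1=\sum_{i\ge1}(K_jF^1)^i.$$
It vanishes on affine fields, because $F^1$ maps these to functions affine in $x$. For constant $\varphi$, the quadratic term satisfies
$$\psi^2=K_j\big(F^2(\varphi,\varphi)+F^1\psi^2\big).$$
Since $F^2(\varphi,\varphi)$ depends only on $t$, we get $\psi^2=0$. Hence $m(\mathcal C_j(F,0))=0$. ∎

*Proof of Lemma 4.2.* Put $A_0=\int|P_j|e^{|X|_j^{1/2}}dX$, which does not depend on $j$ or $L$. Take $L\ge\max(256,2A_0)$. Then for $k>j$ the weight in $|\cdot|_k^\flat$ dominates $e^{4|\cdot|_j^{1/2}}$.

Each factor $P_j\varphi$ costs $A_0$. Comparing the normalizations in (4.1), the term of order $n$ satisfies
$$|\mathcal S_jH^n|_j\le L^{2(k-j)}\big(2A_0L^{j-k}\big)^n\,\big(|P_j|e^{|\cdot|_j^{1/2}}\big)*|H^n|_k^\flat. \tag{A.1}$$
The maximal function of the kernel on the right is at most $Aq_j$. Taking $k=j+1$ proves part 1.

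For part 2, (A.1) already gives the factor $AL^{j-k}$ for $n\ge3$.

For $n=2$, replace each $P_j\varphi(Y_i)$ by $P_j\varphi(X')$, where $X'$ is the output point of $H$. The main term is $\kappa(t')|P_j\varphi(X')|^2$, which contributes at most $A\sup|\kappa|$. The error involves the kernel $P_j(Y_i-\cdot)-P_j(X'-\cdot)$. Its weighted $L^1$ norm is at most
$$A|X'-Y_i|_j\,e^{|X'-Y_i|_j^{1/2}}.$$
Since $|\cdot|_j=L^{j-k}|\cdot|_k$, and the weight in $|H|_k^\flat$ absorbs powers of $|\cdot|_k$, the error is at most $AL^{j-k}\|H\|_k^\flat$.

For $n=1$, replace $P_j\varphi(Y)$ by $P_j\varphi(X')+(y-x')\cdot\nabla P_j\varphi(X')$. By symmetry the first term gives zero. The second gives $\mu(t')\nabla\cdot P_j\varphi(X')$, which contributes at most $A\sup|\mu|$. The kernel of the error has weighted norm at most
$$A|X'-Y|_j^2\,e^{|X'-Y|_j^{1/2}}.$$
This gains $L^{2(j-k)}$, against the factor $L^{k-j}$ in (A.1).

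The identity $m(\mathcal S_jH)=P_jm(H)$ holds because $P_j$ fixes polynomials and $H^1$ kills constants. ∎
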